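\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}{Example}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\DeclareMathOperator{\asdim}{asdim}
\DeclareMathOperator{\vcd}{vcd}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title[Asymptotic dimension of arithmetic and mapping class groups]{The asymptotic dimension of arithmetic groups and mapping class groups}
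\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Asymptotic dimension, virtual cohomological dimension, arithmetic group, mapping class group, automatic group, CAT(0) group, Steinberg module}

\begin{abstract}
We determine the asymptotic dimension of every arithmetic group and of every mapping class group of an orientable surface of finite type. In both cases it equals the virtual cohomological dimension. One tool is a chain-level form of the approximation technique of Guilbault and Moran. It helps reduce the removal of the top cells of a nerve to a problem about rounding real cocycles. We solve that problem in two ways, one using a combing and the other using relations in the dualizing module. Three of the resulting statements follow.\medskip

\noindent\textbf{Theorem.} \emph{An arithmetic subgroup of a semisimple $\Q$-group of $\Q$-rank $r$, with symmetric space $X$, has asymptotic dimension $\dim X-r$.}\smallskip

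\noindent\textbf{Theorem.} \emph{The mapping class group of a closed orientable surface of genus $g\geq2$ has asymptotic dimension $4g-5$.}\smallskip

\noindent\textbf{Theorem.} \emph{If $G$ acts geometrically on a proper CAT(0) space $X$, then the asymptotic dimension of $G$ is either $\dim\partial X+1$ or infinite.}
\end{abstract}
\maketitle

\section{Introduction}

Every finitely generated group below carries a left-invariant word metric. Such a group $G$ has \emph{asymptotic dimension} at most $m$ if, for each $r$, it can be partitioned into uniformly bounded sets so that no ball of radius $r$ meets more than $m+1$ of them. The least such $m$ is denoted $\asdim G$. This invariant was introduced by Gromov \cite{Gro93}.

If $G$ virtually has a finite classifying space, then $\vcd G\leq\asdim G$; see \cite{Gro93,Dra09} or Corollary \ref{cor:high}. The problem of deciding when equality holds goes back to \cite{Gro93}. It holds for hyperbolic groups, by the formula $\asdim G=\dim\partial G+1$ of Buyalo and Lebedeva \cite{BuLe07}. In the other direction, Sapir \cite{Sap14} constructed closed aspherical manifolds whose fundamental groups have infinite asymptotic dimension. For several central families of groups the asymptotic dimension is known to be finite, but the proofs of finiteness do not give its value. Our purpose is to find that value.\medskip

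We begin with arithmetic groups. For these, work of Carlsson and Goldfarb \cite{CaGo04} and of Ji \cite{Ji04} bounds the asymptotic dimension by the dimension of the symmetric space. That bound exceeds the virtual cohomological dimension, computed by Borel and Serre \cite{BoSe73}, by the $\Q$-rank.

\begin{theorem}\label{thm:arith}
Let $\Gamma$ be an arithmetic subgroup of a connected semisimple algebraic $\Q$-group $\mathbf G$, and let $X$ be the symmetric space of maximal compact subgroups of $\mathbf G(\R)$. Then
\[
\asdim\Gamma=\vcd\Gamma=\dim X-\operatorname{rank}_{\Q}\mathbf G .
\]
In particular, $\asdim\SL_n(\Z)=n(n-1)/2$ and $\asdim\operatorname{Sp}_{2g}(\Z)=g^2$.
\end{theorem}

The second theorem concerns groups with a \emph{graded combing}, a notion defined in \S\ref{sec:comb}. All automatic groups, CAT(0) groups and hierarchically hyperbolic groups have one. The groups need not be virtually torsion-free.

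\begin{theorem}\label{thm:comb}
If $G$ has a graded combing and $\asdim G<\infty$, then
\[
\asdim G=\max\{\,j\mid H^j(G;\Z G)\neq0\,\}.
\]
\end{theorem}

Bell and Fujiwara \cite{BeFu08} computed the asymptotic dimension of mapping class groups in genus at most two. Bestvina, Bromberg and Fujiwara \cite{BBF15} proved finiteness in every genus, and Behrstock, Hagen and Sisto \cite{BHS17} obtained an upper bound quadratic in the complexity of the surface. Theorem \ref{thm:comb} turns finiteness into an exact formula.

\begin{corollary}\label{cor:mcg}
Let $S_{g,p}$ be the orientable surface of genus $g$ with $p$ punctures, where $2g-2+p>0$. Then
\[
\asdim\Mod(S_{g,p})=\vcd\Mod(S_{g,p})=
\begin{cases}
p-3 & \text{if } g=0,\\
4g-5 & \text{if } p=0,\\
4g-4+p & \text{if } g,p>0.
\end{cases}
\]
\end{corollary}

It also extends the Buyalo--Lebedeva formula to nonpositive curvature. We do not prove that all CAT(0) groups have finite asymptotic dimension.

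\begin{corollary}\label{cor:cat0}
If $G$ acts geometrically on a proper CAT(0) space $X$ and $\asdim G<\infty$, then $\asdim G=\dim\partial X+1$. This applies to every group acting geometrically on a CAT(0) cube complex. Moreover, $\asdim W=\vcd W$ for every finitely generated Coxeter group $W$.
\end{corollary}

The last statement comes out of the proof of Theorem \ref{thm:arith}. It answers a question of Dranishnikov recorded in the introduction of \cite{Sap14}.

\begin{theorem}\label{thm:pd}
A Poincar\'e duality group of dimension $n$, for instance the fundamental group of a closed aspherical $n$-manifold, has asymptotic dimension $n$ or $\infty$.
\end{theorem}

One of our tools parallels \cite[\S5]{GuMo19}. There Guilbault and Moran approximate large-scale uniform functions into uniformly contractible ANRs by continuous maps, and deduce that boundedly close maps are boundedly homotopic. They use this to move a boundary from one space to another. We use a chain-level version, proved in \S\ref{sec:approx}, to move cocycles around a single group. A main antecedent is Dranishnikov's work \cite{Dra09}, which relates asymptotic dimension to bounded cohomology of nerves by means of obstruction theory. The proof of Theorem \ref{thm:lower} follows that idea, and it requires integral primitives whose size does not depend on the scale. Our contribution is the construction of those primitives: Proposition \ref{prop:primitive} derives them from a rounding property, which is then established in \S\ref{sec:comb} and \S\ref{sec:diffuse}.

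\section{Background on asymptotic dimension and cohomology}\label{sec:background}

A simplicial complex $N$ will be given the $\ell^1$ metric on barycentric coordinates. For a map $f:G\to N$ and a vertex $w$, let $f_w(x)$ be the $w$-coordinate of $f(x)$. The \emph{carrier} of $f(x)$ is the simplex spanned by the vertices $w$ with $f_w(x)>0$. We call $f$ \emph{cobounded} if the sets $\{x\mid f_w(x)>0\}$ are uniformly bounded. The following characterization is standard \cite{Gro93,BeDr08}. (It is often stated for the $\ell^2$ metric, which is equivalent when the dimension is bounded.)

\begin{proposition}\label{prop:nerve}
We have $\asdim G\leq m$ if and only if, for every $\eta>0$, there is a cobounded $\eta$-Lipschitz map from $G$ to a simplicial complex of dimension at most $m$.
\end{proposition}

Now let $G$ be of type $FP_\infty$. Fix a resolution $F_*\to\Z$ by finitely generated free left $\Z G$-modules with chosen bases. A \emph{$j$-cell} is an element $x\sigma$, where $x\in G$ and $\sigma$ is a basis element of $F_j$; we say that it is \emph{located at} $x$. The cells form a $\Z$-basis of $F_*$.

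Let $C^j_{\Z}$ and $C^j_{\R}$ be the groups of finitely supported integer-valued and real-valued functions on the $j$-cells. The group $G$ acts on them by translation, and $\sigma^*$ denotes the indicator function of a cell $\sigma$. We view cochains as homomorphisms on $F_j$ and write composition as juxtaposition, so that $\delta c=c\partial$. There is a natural identification
\[
H^j(C^*_{\Z})=H^j(G;\Z G),
\]
where the usual right action on the second group is converted to a left action. If $\vcd G$ is defined and finite, then it is the largest $j$ for which this group is nonzero. See \cite[Ch.~VIII]{Bro82}.

The \emph{support} of a chain or cochain will mean the subset of $G$ consisting of the locations of the cells with nonzero coefficient. For a real cochain $c$, we write $\|c\|_\infty$ for its supremum norm, and $\lfloor c\rfloor$ and $\{c\}$ for its pointwise integer and fractional parts. Both parts are supported in $\supp c$.

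\begin{definition}
A homomorphism $F_i\to F_j$ or $C^i_{\Z}\to C^j_{\Z}$ is \emph{controlled} if its matrix with respect to the cells has bounded entries, and the entry for a pair of cells vanishes whenever their locations are farther apart than some constant.
\end{definition}

Equivariant homomorphisms are controlled, but a controlled homomorphism need not be equivariant. Sums, composites and transposes of controlled homomorphisms are controlled. A controlled homomorphism, extended to real coefficients, is bounded for $\|\cdot\|_\infty$ and enlarges supports by a bounded distance.

We also need the standard resolution $T_*$, in which $T_j$ is the free abelian group on the tuples $(x_0,\dots,x_j)$ of elements of $G$. Fix equivariant, augmentation-preserving chain maps and an equivariant chain homotopy
\begin{equation}\label{eq:comparison}
\alpha:T_*\to F_*,\qquad\beta:F_*\to T_*,\qquad \mathrm{id}-\beta\alpha=\partial D+D\partial .
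\end{equation}
In each degree there are finitely many orbits of tuples of diameter at most $R$. So, for such a tuple $t$, the chains $\alpha t$ and $Dt$ have bounded $\ell^1$ norm and lie within a bounded distance of $t$. These bounds depend only on $R$ and the degree.

\section{Chain approximations and controlled homotopies}\label{sec:approx}

The first two lemmas of this section are algebraic counterparts of Proposition 5.2 and Corollary 5.3 of \cite{GuMo19}. It will be important that the estimate in the first one is local.

Choose a total order on the set $G$. Let $\nu:T_*\to T_*$ send a tuple with a repeated entry to zero, and any other tuple to its increasing rearrangement times the sign of the rearrangement. This is a chain map, since it is the projection to oriented simplicial chains followed by the section given by the order. An arbitrary function $\varphi:G\to G$ acts on tuples by a chain map $\varphi_*$. Its \emph{chain approximation} is
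\[
\varphi_\sharp=\alpha\nu\varphi_*\beta:F_*\to F_* .
\]
We write $B[x,r]$ for a closed ball in $G$.

\begin{lemma}\label{lem:approx}
For each $j$ there are a number $a_j$ and a function $R_j:[0,\infty)\to[0,\infty)$ such that the following hold for every function $\varphi:G\to G$ and every $j$-cell $\sigma$, located at $x$.
\begin{enumerate}
\item If $\diam\varphi(B[x,a_j])\leq r$, then $\varphi_\sharp\sigma$ is supported in $B[\varphi(x),R_j(r)]$ and has $\ell^1$ norm at most $R_j(r)$.
\item If $\varphi$ takes at most $j$ values on $B[x,a_j]$, then $\varphi_\sharp\sigma=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By equivariance, there is an $a_j$ such that $\beta\sigma$ is a signed sum of a bounded number of tuples with entries in $B[x,a_j]$. In case (1), the map $\nu\varphi_*$ sends each of them to zero or, up to sign, to a tuple with entries in $B[\varphi(x),r]$. The assertion follows from the equivariance of $\alpha$. In case (2), each tuple acquires a repeated entry and is killed by $\nu$.
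\end{proof}

\begin{lemma}\label{lem:homotopy}
Suppose that $\varphi$ is boundedly close to the identity. Then $\varphi_\sharp$ is controlled in each degree, and $\mathrm{id}-\varphi_\sharp=\partial J+J\partial$ for some $J$ that is controlled in each degree. In particular, $z-z\varphi_\sharp=\delta(zJ)$ for every cocycle $z$.
\end{lemma}

\begin{proof}
The first claim follows from Lemma \ref{lem:approx}. Suppose that $J$ has been constructed below degree $j$, and let $\sigma$ be a $j$-cell located at $x$. Then
\[
x^{-1}(\sigma-\varphi_\sharp\sigma-J\partial\sigma)
\]
is a cycle, of augmentation zero if $j=0$. Its support and its coefficients are bounded independently of $\sigma$, so only finitely many cycles arise in this way. Choose a filling for each of them, and let $J\sigma$ be the translate by $x$ of the appropriate filling.
\end{proof}

\begin{corollary}\label{cor:high}
If $j>\asdim G$, then there are controlled maps $h_1:C^j_{\Z}\to C^{j-1}_{\Z}$ and $h_2:C^{j+1}_{\Z}\to C^j_{\Z}$ with $\delta h_1+h_2\delta=\mathrm{id}$. Hence $H^j(G;\Z G)=0$.
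\end{corollary}

\begin{proof}
Partition $G$ into uniformly bounded sets so that each ball of radius $a_j$ meets at most $j$ of them. Let $\varphi$ collapse each set to one of its points. Then $\varphi_\sharp=0$ on $F_j$ by Lemma \ref{lem:approx}(2). Now transpose the homotopy of Lemma \ref{lem:homotopy}.
\end{proof}

\begin{proposition}\label{prop:projection}
Suppose that $m\geq1$, $\asdim G\leq m$ and $H^m(G;\Z G)=0$. Then there is a controlled map $h:C^m_{\Z}\to C^{m-1}_{\Z}$ with $\delta h\delta=\delta$. Consequently
\[
\pi=\mathrm{id}-h\delta
\]
is a controlled projection of $C^{m-1}_{\Z}$ onto its subgroup of cocycles, and likewise over $\R$.
\end{proposition}

\begin{proof}
Take $h_1$ from Corollary \ref{cor:high} with $j=m+1$, so that $\delta h_1\delta=\delta$ on $C^m_{\Z}$. For each $m$-cell $\sigma$, the cochain $\sigma^*-h_1\delta\sigma^*$ is a cocycle, and hence a coboundary. When the location of $\sigma$ is translated to the identity, only finitely many such cochains occur. Choose a primitive for each, and translate back to define $h\sigma^*$. Then $h$ is controlled and $\delta h=\mathrm{id}-h_1\delta$, which gives $\delta h\delta=\delta$. It follows that $\delta\pi=0$, and clearly $\pi$ fixes every cocycle.
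\end{proof}

\section{Rounding cocycles and lowering dimension}\label{sec:lower}

\begin{definition}\label{def:rounding}
A group $G$ of type $FP_\infty$ has the \emph{rounding property in degree} $n\geq1$ if, for every $\varepsilon>0$, there is a $\rho$ such that every cocycle $z\in C^n_{\R}$ can be written as
\[
z=k+s+\delta e,\qquad k\in C^n_{\Z},\quad s\in C^n_{\R},\quad e\in C^{n-1}_{\R},
\]
where $\|s\|_\infty\leq\varepsilon$ and $k$, $s$, $e$ are supported within distance $\rho$ of $\supp z$.
\end{definition}

The radius $\rho$ is not allowed to depend on $z$. All of our results will be deduced from the following theorem.

\begin{theorem}\label{thm:lower}
Let $G$ be of type $FP_\infty$ and let $m\geq2$. Suppose that $\asdim G\leq m$, that $H^m(G;\Z G)=0$, and that $G$ has the rounding property in degree $m-1$. Then $\asdim G\leq m-1$.
\end{theorem}

We assume these hypotheses for the rest of the section, and we fix $h$ and $\pi$ as in Proposition \ref{prop:projection}. Put $\gamma=1/(2m+2)$.

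Let $f:G\to N$ be a cobounded $\eta$-Lipschitz map to a complex of dimension at most $m$. For each $x\in G$, choose a vertex $v(x)$ at which $f(x)$ has its largest coordinate; thus $f_{v(x)}(x)\geq2\gamma$. Given an $m$-simplex $\tau$ of $N$ with ordered vertices $w_0,\dots,w_m$, put
\[
\mu_\tau(x)=\min_jf_{w_j}(x).
\]
This function is $\eta$-Lipschitz and finitely supported, and $\mu_\tau(x)>0$ exactly when $\tau$ is the carrier of $f(x)$. Define $p(x)\in\R^{m+1}$ by letting $p_j(x)=1$ if $v(x)=w_j$, and $p_j(x)=0$ otherwise. Set
\[
o_\tau(x_0,\dots,x_m)=\det\bigl(p(x_0),\dots,p(x_m)\bigr).
\]
This is the degree with which $(v(x_0),\dots,v(x_m))$ covers $\tau$, so it is the obstruction to pushing off the interior of $\tau$. The essential feature of the next proposition is that the bound in (2) does not involve $R$.

\begin{proposition}\label{prop:primitive}
For every $R>0$ there is an $\eta_0>0$ with the following property. If $f$ and $\tau$ are as above and $\eta\leq\eta_0$, then there is an integer-valued function $u_\tau$ on the tuples $(x_0,\dots,x_{m-1})$ of diameter at most $R$ such that
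\begin{enumerate}
\item $\delta u_\tau=o_\tau$ on tuples of diameter at most $R$,
\item $|u_\tau|\leq2m+1$, and
\item if $u_\tau(x_0,\dots,x_{m-1})\neq0$, then $\mu_\tau(x_i)\geq\gamma/4$ for all $i$.
\end{enumerate}
\end{proposition}

\begin{proof}
We drop the subscript $\tau$, and let $K=\{x\mid\mu(x)\geq\gamma/2\}$, a finite set.\medskip

\noindent\textbf{Step 1.} \emph{The cochain $o$ differs from a small real cochain by the coboundary of a bounded one.}\medskip

Define $q(x)\in\R^{m+1}$ by
\[
q_j(x)=\frac{\max\{f_{w_j}(x)-\gamma,0\}}{\sum_w\max\{f_w(x)-\gamma,0\}},
\]
where $w$ runs over all vertices of $N$. The denominator is at least $1-(m+1)\gamma=1/2$, so $q$ is $4\eta$-Lipschitz for the $\ell^1$ norm. The vectors $p(x)$ and $q(x)$ have $\ell^1$ norm at most $1$. If $x\in K$, each of them has coordinate sum $1$. If $f_{w_j}(x)\leq\gamma$, then $p_j(x)=q_j(x)=0$.

Call a tuple \emph{short} if its diameter is at most $\gamma/(2\eta)$. On short tuples define
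\begin{align*}
\omega(x_0,\dots,x_m)&=\det\bigl(q(x_0),\dots,q(x_m)\bigr),\\
b(x_0,\dots,x_{m-1})&=\sum_{i=0}^{m-1}(-1)^i\det\bigl(q(x_0),\dots,q(x_i),p(x_i),\dots,p(x_{m-1})\bigr).
\end{align*}
Suppose that a short tuple has an entry outside $K$. Then some $f_{w_j}$ is less than $\gamma$ at all of its entries, so every determinant formed from those entries has a zero row. Thus, on short tuples, $o$, $\omega$ and $b$ vanish unless all entries lie in $K$.

We claim that
\begin{equation}\label{eq:prism}
\delta b=o-\omega\qquad\text{on short tuples.}
\end{equation}
If some entry lies outside $K$, every term vanishes, as we have just seen. Otherwise, all of the vectors involved lie in the hyperplane of coordinate sum $1$. The determinant is a cocycle on tuples of points in that hyperplane, and \eqref{eq:prism} is the usual prism identity for the pair of maps $q,p$.

Hadamard's inequality, applied in the case of $\omega$ after subtracting the first column from the second, gives
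\begin{equation}\label{eq:bounds}
|b|\leq m,\qquad|\omega(t)|\leq4\eta\diam t .
\end{equation}

\noindent\textbf{Step 2.} \emph{Construction of $u$.}\medskip

Choose $\varepsilon>0$ such that $\varepsilon\|\alpha t\|_1\leq1/(2m+4)$ for all tuples $t\in T_{m-1}$ of diameter at most $R$, and let $\rho$ be given by the rounding property. These choices do not depend on $f$, $\tau$ or $\eta$. Every tuple on which $o$, $\omega$ or $b$ is evaluated below has diameter bounded in terms of $R$, so we may take $\eta$ small enough that all of them are short.

Let $c=b\beta\in C^{m-1}_{\R}$. By \eqref{eq:prism}, $\delta c=o\beta-\omega\beta$, and hence $c=\pi c+h(o\beta)-h(\omega\beta)$. Write the cocycle $\pi c$ as $k+s+\delta e$ according to Definition \ref{def:rounding}. Then
\[
c=k'+s'+\delta e,\qquad\text{where}\quad k'=k+h(o\beta),\quad s'=s-h(\omega\beta),
\]
and $k'$ is integral. On tuples of diameter at most $R$, equations \eqref{eq:comparison} and \eqref{eq:prism} give
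\[
b=c\alpha+(o-\omega)D+\delta(bD)=(k'\alpha+oD)+r+\delta y,
\]
where $r=s'\alpha-\omega D$ and $y=e\alpha+bD$. Define
\begin{equation}\label{eq:u}
u=k'\alpha+oD+\delta\lfloor y\rfloor=b-r-\delta\{y\}.
\end{equation}
The first expression shows that $u$ is integer-valued.\medskip

\noindent\textbf{Step 3.} \emph{Verification of (1)--(3).}\medskip

By \eqref{eq:bounds}, on tuples of diameter at most $R$ the cochains $\omega$, $\omega D$ and $(h(\omega\beta))\alpha$ are bounded by $\eta$ times a constant depending only on $R$. In view of the choice of $\varepsilon$, for small $\eta$ we have
\[
|r|\leq\frac1{m+2}\qquad\text{and}\qquad|\omega|<\frac1{m+2}
\]
on such tuples. The second expression in \eqref{eq:u} yields $\delta u-o=-\omega-\delta r$. The left side is an integer. The right side has absolute value less than $1$, because $\delta r$ is a sum of $m+1$ terms. This proves (1). Since $\delta\{y\}$ is a sum of $m$ terms of absolute value less than $1$, the same expression proves (2).

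Finally, $c$, $o\beta$ and $\omega\beta$ are supported within a fixed distance of $K$. So $k'$, $s'$ and $e$ are supported within $\rho$ plus a fixed distance of $K$. By \eqref{eq:u}, there is a $\rho'$, depending only on $R$ and $\rho$, such that all entries of a tuple on which $u\neq0$ lie within $\rho'$ of $K$. Requiring $\eta\rho'\leq\gamma/4$ gives (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Let $0<\eta'<1$, and choose a cobounded $\eta'$-Lipschitz map $g:G\to N'$ with $\dim N'\leq m$. We may assume that every simplex of $N'$ is a face of the carrier of some $g(x)$. Order the vertices of $N'$, and for each vertex $i$ choose $x_i\in G$ with $g_i(x_i)>0$. Each simplex of $N'$ then determines a tuple in $G$. Choose $R$ so that all of these tuples have diameter at most $R$, and so that $d(x,x_i)\leq R$ whenever $g_i(x)>0$.

Next choose a cobounded $\eta$-Lipschitz map $f:G\to N$ with $\dim N\leq m$, where $\eta R<\gamma/4$ and $\eta$ is small enough for Proposition \ref{prop:primitive}. We regard each $o_\tau$ and $u_\tau$ as a simplicial cochain on $N'$.

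Put $\psi(i)=v(x_i)$. If $i$ and $j$ are vertices of a common simplex, then
\begin{equation}\label{eq:carrier}
f_{\psi(j)}(x_i)\geq2\gamma-\eta R>0 .
\end{equation}
So $\psi$ is a simplicial map $N'\to N$, and it sends every simplex containing $i$ into the carrier of $f(x_i)$.

Say that a simplex of $N'$ is \emph{marked} by an $m$-simplex $\tau$ of $N$ if $\mu_\tau(x_i)>0$ for each of its vertices $i$. A simplex is marked by at most one $\tau$, and in that case $\psi$ sends it into $\tau$. By \eqref{eq:carrier}, a simplex sent onto $\tau$ is marked by $\tau$. By Proposition \ref{prop:primitive}(3) and the inequality $\eta R<\gamma/4$, if $u_\tau(\sigma)\neq0$, then every simplex containing $\sigma$ is marked by $\tau$.

We now define $\psi':N'\to N^{(m-1)}$. On the $(m-2)$-skeleton it agrees with $\psi$. Let $\sigma$ be an $(m-1)$-simplex. If $u_\tau(\sigma)=0$ for all $\tau$, put $\psi'=\psi$ on $\sigma$. Otherwise there is exactly one $\tau$ with $u_\tau(\sigma)\neq0$. In that case, let $\psi'|_\sigma$ be a map into the sphere $\partial\tau$ that agrees with $\psi$ on $\partial\sigma$ and differs from $\psi|_\sigma$ by the element $-u_\tau(\sigma)$ of $\pi_{m-1}(\partial\tau)=\Z$.

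Let $\Delta$ be an $m$-simplex of $N'$. If $\Delta$ is unmarked, then none of its faces has been altered and $\psi(\Delta)\subseteq N^{(m-1)}$; we put $\psi'=\psi$ on $\Delta$. If $\Delta$ is marked by $\tau$, then $\psi'$ maps $\partial\Delta$ to $\partial\tau$ with degree
\[
o_\tau(\Delta)-\delta u_\tau(\Delta)=0,
\]
so it extends to a map $\Delta\to\partial\tau$.

Identify simplices with standard ones by means of the vertex orders. The data for an altered $(m-1)$-simplex consist of a function $\{0,\dots,m-1\}\to\{0,\dots,m\}$ and an integer of absolute value at most $2m+1$. Choose one piecewise linear map for each of these finitely many possibilities. Only finitely many maps $\partial\Delta\to\partial\tau$ can then occur, and we choose one piecewise linear extension for each map of degree zero. With these choices, $\psi'$ is $\Lambda$-Lipschitz on every simplex, where $\Lambda$ depends only on $m$.

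Suppose that $y,y'\in N'$ are at distance less than $1$. Their coordinatewise minimum, rescaled to have coordinate sum $1$, lies in both carriers and is within $\|y-y'\|_1$ of each point. Hence $\|\psi'(y)-\psi'(y')\|_1\leq2\Lambda\|y-y'\|_1$. Applying this to the images of adjacent elements of $G$ shows that $\psi'g$ is $2\Lambda\eta'$-Lipschitz.

Like $\psi$, the map $\psi'$ sends every simplex containing $i$ into the carrier of $f(x_i)$. So, if $\psi'g(x)$ has a positive $w$-coordinate, then $x$ is within $R$ of the set where $f_w>0$. Thus $\psi'g$ is cobounded. Since $\eta'$ was arbitrary, Proposition \ref{prop:nerve} gives $\asdim G\leq m-1$.
\end{proof}

\section{Groups with graded combings}\label{sec:comb}

Our first source of the rounding property is geometric. Let $\N=\{0,1,2,\dots\}$.

\begin{definition}
A \emph{graded combing} of $G$ consists of a constant $\kappa$, a function $\ell:G\to\N$ and, for each $x\in G$, a sequence $x(0),x(1),\dots$ in $G$, such that for all $x,y\in G$ and $t,t'\in\N$:
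\begin{enumerate}
\item $x(0)=1$, and $x(t)=x$ when $t\geq\ell(x)$;
\item $d(x(t),y(t'))\leq\kappa\,(d(x,y)+|t-t'|)$ and $|\ell(x)-\ell(y)|\leq\kappa\,d(x,y)$;
\item $|\ell(x(t))-t|\leq\kappa$ when $t\leq\ell(x)$.
\end{enumerate}
\end{definition}

The first two conditions give a bounded combing in the usual sense, so $G$ is of type $FP_\infty$ by \cite{Alo92}.

\begin{example}\label{ex:auto}
Let $G$ be automatic, and choose an automatic structure with uniqueness. Let $\ell(x)$ be the length of the word representing $x$, and let $x(t)$ be the element represented by its prefix of length $\min\{t,\ell(x)\}$. Condition (2) follows from the fellow traveler and bounded length difference properties \cite[Ch.~2]{Eps92}. A prefix of an accepted word can be completed to an accepted word by adding at most $C$ letters, where $C$ is the number of states of the word acceptor. So, for $t\leq\ell(x)$, the point $x(t)$ is within $C$ of some $y$ with $t\leq\ell(y)\leq t+C$. After enlarging $\kappa$, this gives (3).
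\end{example}

\begin{example}\label{ex:cat0}
Let $G$ act isometrically, metrically properly and coboundedly on a geodesic space $X$ with base point $o$. Suppose that geodesics $c_\xi:[0,1]\to X$ from $o$ to each point $\xi$ can be chosen with $d(c_\xi(t),c_\zeta(t))\leq d(\xi,\zeta)$. Put $\ell(x)=1+\lceil d(o,xo)\rceil$. For $0<t<\ell(x)$, choose $x(t)$ so that $x(t)o$ is uniformly close to the point of $c_{xo}$ at distance $\min\{t,d(o,xo)\}$ from $o$. By the \v{S}varc--Milnor Lemma, this is a graded combing. The hypothesis holds when $X$ is CAT(0), and also when $X$ is injective \cite{Lan13}. Hierarchically hyperbolic groups act in this way on injective spaces \cite{HHP23} and have finite asymptotic dimension \cite{BHS17}, so Theorem \ref{thm:comb} applies to all of them.
\end{example}

\begin{proposition}\label{prop:comb}
Suppose that $G$ has a graded combing, $m\geq2$, $\asdim G\leq m$ and $H^m(G;\Z G)=0$. Then $G$ has the rounding property in degree $n=m-1$.
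\end{proposition}

\begin{proof}
Let $\pi$ be the projection of Proposition \ref{prop:projection}, and suppose that it enlarges supports by at most $a'$. Let $a=a_n$ be as in Lemma \ref{lem:approx}. For a large integer $L$, consider the unions of shells
\[
\Sigma(t)=\{\,x\in G\mid \ell(x)\text{ is within $t$ of a positive multiple of }L\,\}.
\]
The integers $t_1,\dots,t_4$ and the constants $M_1,M_2$ below will be independent of $L$ and of the given cocycle $z\in C^n_{\R}$.\medskip

\noindent\textbf{Step 1.} \emph{Moving $z$ onto the shells.}\medskip

Define $\varphi(x)=x(L\lfloor\ell(x)/L\rfloor)$. This function moves points by at most $\kappa L$. Let $\sigma$ be an $n$-cell located at a point $x\notin\Sigma(\kappa a)$. Then $\lfloor\ell/L\rfloor$ is constant on $B[x,a]$. If its value is zero, then $\varphi$ is constant on that ball, and $\varphi_\sharp\sigma=0$ by Lemma \ref{lem:approx}(2). Otherwise $\varphi$ is $\kappa$-Lipschitz on the ball and $\varphi(x)\in\Sigma(\kappa)$. By Lemma \ref{lem:approx}(1), there is therefore a $t_1$ such that
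\begin{equation}\label{eq:shell}
\supp\varphi_\sharp\sigma\subseteq\Sigma(t_1)\quad\text{for every $n$-cell $\sigma$ located outside }\Sigma(\kappa a).
\end{equation}

Write $z=z'+z''$, where $z'$ is the part of $z$ on cells located in $\Sigma(t_1+\kappa a')$. Then $z=\pi z'+\pi z''$, and the cocycle $\pi z''$ vanishes on all cells located in $\Sigma(t_1)$. By \eqref{eq:shell}, the cocycle $(\pi z'')\varphi_\sharp$ is supported in $\Sigma(\kappa a)$. Hence
\[
z_1=\pi z'+(\pi z'')\varphi_\sharp
\]
is a cocycle supported in some $\Sigma(t_2)$. By Lemma \ref{lem:homotopy}, $z-z_1=\delta((\pi z'')J)$ with $J$ controlled.\medskip

\noindent\textbf{Step 2.} \emph{Removing the integer part.}\medskip

The values of $z_1$ may be very large. Put $k=\pi\lfloor z_1\rfloor$ and $z_2=\pi\{z_1\}$, so that $z_1=\pi z_1=k+z_2$. Then $k$ is integral, and $z_2$ is a cocycle supported in some $\Sigma(t_3)$, with $\|z_2\|_\infty\leq M_1$.\medskip

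\noindent\textbf{Step 3.} \emph{Averaging along the combing.}\medskip

For $0\leq i<L$, let $\varphi_i(x)=x(\max\{\ell(x)-i,0\})$. Each $\varphi_i$ is $\kappa(1+\kappa)$-Lipschitz and moves points by at most $\kappa L$. Set
\[
s=\frac1L\sum_{i=0}^{L-1}z_2(\varphi_i)_\sharp .
\]
By Lemma \ref{lem:homotopy}, $z_2-s=\delta\bigl(\frac1L\sum_iz_2J_i\bigr)$ with each $J_i$ controlled.

Let $\sigma$ be an $n$-cell located at $x$. By Lemma \ref{lem:approx}(1), the chain $(\varphi_i)_\sharp\sigma$ has bounded $\ell^1$ norm and lies within a bounded distance of $\varphi_i(x)$, with bounds independent of $i$ and $L$. So $|z_2((\varphi_i)_\sharp\sigma)|\leq M_2$. Moreover, by condition (3), there is a $t_4$ such that this number is zero unless $\max\{\ell(x)-i,0\}$ is within $t_4$ of a positive multiple of $L$. If $L>t_4$, that happens for at most $2t_4+1$ values of $i$. Therefore
\[
\|s\|_\infty\leq M_2(2t_4+1)/L .
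\]

Given $\varepsilon$, fix $L$ so large that the right side is at most $\varepsilon$. We have written $z=k+s+\delta e$, where $e=(\pi z'')J+\frac1L\sum_iz_2J_i$. Each operation used enlarges supports by a distance that depends on $L$ but not on $z$. This provides the required $\rho$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:comb}]
Let $m=\asdim G$. By Corollary \ref{cor:high}, it is enough to show that $H^m(G;\Z G)\neq0$. If $m=0$, then $G$ is finite and this is clear. Suppose that $m\geq1$ and $H^m(G;\Z G)=0$.

If $m=1$, then $G$ is infinite, so $C^0_{\Z}$ contains no nonzero cocycle. Proposition \ref{prop:projection} gives $h\delta=\mathrm{id}$ on $C^0_{\Z}$. Transposing, we find that $\partial:F_1\to F_0$ is onto, whereas its cokernel is $\Z$. If $m\geq2$, then Proposition \ref{prop:comb} and Theorem \ref{thm:lower} give $\asdim G\leq m-1$. Both cases are impossible.
\end{proof}

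\begin{proof}[Proof of Corollary \ref{cor:mcg}]
These groups are automatic by Mosher \cite{Mos95}, have finite asymptotic dimension by \cite{BBF15}, and have the stated virtual cohomological dimensions by Harer \cite{Har86}. Apply Example \ref{ex:auto} and Theorem \ref{thm:comb}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cat0}]
We may assume that $G$ is infinite. The groups $H^*(G;\Z G)$ and $H^*_c(X;\Z)$ are isomorphic, since both compute the coarse cohomology of $G$ \cite[Ch.~5]{Roe03}. By Geoghegan and Ontaneda \cite{GeOn07}, the top degree in which $H^*_c(X;\Z)$ is nonzero is $\dim\partial X+1$. So the first assertion follows from Example \ref{ex:cat0} and Theorem \ref{thm:comb}. Finite-dimensional CAT(0) cube complexes have finite asymptotic dimension \cite{Wri12}. Finitely generated Coxeter groups are CAT(0) groups of finite virtual cohomological dimension \cite{Dav08}, and they have finite asymptotic dimension \cite{DrJa99}.
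\end{proof}

\section{Diffuse modules}\label{sec:diffuse}

Groups such as $\SL_3(\Z)$ are neither automatic nor CAT(0). For them we derive the rounding property from the structure of the top cohomology module.

A \emph{generating system} for a $\Z G$-module $M$ is a free $G$-set $\Omega$ with finitely many orbits, together with an equivariant surjection $\Z[\Omega]\to M$. After choosing orbit representatives, we define locations, supports and $\|\cdot\|_\infty$ as in \S\ref{sec:background}. A \emph{$\rho$-relation} is an element of the kernel of $\Z[\Omega]\to M$ whose support has diameter at most $\rho$.

\begin{definition}\label{def:diffuse}
The module $M$ is \emph{diffuse} if it has a generating system with the following property. For every $\varepsilon>0$ there is a $\rho$ such that every $c\in\R[\Omega]$ can be written as
\[
c=k+s+\sum_i\lambda_iy_i\qquad\text{(a finite sum)},
\]
where $k\in\Z[\Omega]$, $\|s\|_\infty\leq\varepsilon$, $\lambda_i\in\R$, each $y_i$ is a $\rho$-relation, and $k$, $s$ and the $y_i$ are supported within $\rho$ of $\supp c$.
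\end{definition}

The zero module is diffuse, since every generator is then a relation.

\begin{lemma}\label{lem:independent}
If $M$ is diffuse, then every generating system for $M$ has the property in Definition \ref{def:diffuse}.
\end{lemma}

\begin{proof}
Suppose that $\Omega$ has the property, and let $\Omega'$ be another system. Choose equivariant maps $A:\Z[\Omega']\to\Z[\Omega]$ and $B:\Z[\Omega]\to\Z[\Omega']$ covering the identity of $M$. They are bounded for $\|\cdot\|_\infty$ and enlarge supports by a bounded distance. For $c\in\R[\Omega']$ we have
\[
c=B(Ac)+\sum_{\xi\in\Omega'}c(\xi)\,(\xi-BA\xi),
\]
and the elements $\xi-BA\xi$ are relations supported within a bounded distance of $\xi$. Now decompose $Ac$, using a suitably smaller $\varepsilon$, and apply $B$.
\end{proof}

\begin{lemma}\label{lem:induce}
Let $H_1,\dots,H_l$ be finitely generated subgroups of $G$. For each $i$, let $M_i$ be a diffuse $\Z H_i$-module with an $H_i$-equivariant homomorphism $M_i\to M$. If the images generate $M$ as a $\Z G$-module, then $M$ is diffuse.
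\end{lemma}

\begin{proof}
If $\Omega_i$ is a generating system for $M_i$, then $\Omega=\coprod_iG\times_{H_i}\Omega_i$ is one for $M$. It is a disjoint union of translates $g\Omega_i$, one for each $i$ and each coset $gH_i$. Decompose the restriction of $c$ to each translate separately, within that translate. The small terms involve disjoint subsets of $\Omega$, so their sum still has norm at most $\varepsilon$. The conditions on supports hold because the inclusions $H_i\to G$ are Lipschitz and left translations are isometries.
\end{proof}

Both of the examples that we need come from the next lemma.

\begin{lemma}\label{lem:forest}
Let $\Omega$ be a generating system for $M$, and let $\ell:\Omega\to\Z$ be a function. Suppose that each $\xi\in\Omega$ is assigned a finite set of \emph{children} in $\Omega$ so that
\begin{enumerate}
\item distinct elements have no child in common;
\item each child $\xi'$ of $\xi$ is within a fixed distance of $\xi$, and $\ell(\xi')=\ell(\xi)+1$;
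\item $\xi$ has the same image in $M$ as a sum $S\xi$ of its children with coefficients $\pm1$.
\end{enumerate}
Then $M$ is diffuse.
\end{lemma}

\begin{proof}
Extend $S$ linearly to $\R[\Omega]$. By (1), it does not increase $\|\cdot\|_\infty$. Fix an integer $L\geq1/\varepsilon$. For $\xi\in\Omega$, let $j(\xi)\in\{0,\dots,L-1\}$ be such that $L$ divides $\ell(\xi)+j(\xi)$. Given $c$, put
\[
c_1=\sum_\xi c(\xi)\,S^{j(\xi)}\xi,\qquad k=\lfloor c_1\rfloor,\qquad s=\frac1L\sum_{j=0}^{L-1}S^j\{c_1\}.
\]
The term $S^j\{c_1\}$ involves only elements with $\ell\equiv j\pmod L$, so $\|s\|_\infty\leq1/L$. By telescoping, $c-c_1$ and $\{c_1\}-s$ are real combinations of relations $\xi-S\xi$. Everything involved descends, in at most $2L$ steps, from elements occurring in $c$. So (2) gives the required $\rho$.
\end{proof}

\begin{example}\label{ex:cyclic}
The trivial module $\Z$ over an infinite cyclic group $\langle g\rangle$ is diffuse. Take $\Omega=\langle g\rangle$ and $\ell(g^i)=i$, and let $g^{i+1}$ be the only child of $g^i$.
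\end{example}

\begin{example}\label{ex:farey}
Let $\St_2$ be the kernel of the augmentation $\Z[\mathbb P^1(\Q)]\to\Z$, and let $H$ be a torsion-free subgroup of finite index in $\SL_2(\Z)$. Then $\St_2$ is a diffuse $\Z H$-module.

Indeed, $H$ acts freely, with finitely many orbits, on the set $\Omega$ of edges of the Farey tessellation. Orient the edges $H$-invariantly, and send the edge from $a$ to $b$ to $[b]-[a]$. Since the Farey graph is connected, this is a generating system. Choose an end of the trivalent tree dual to the tessellation. Each edge $\xi$ borders one triangle on the side away from that end. Let the other two sides of this triangle be the children of $\xi$, and let $\ell$ be given by a Busemann function of the end. The hypotheses of Lemma \ref{lem:forest} are satisfied.
\end{example}

\begin{proposition}\label{prop:diffuse}
Suppose that $G$ is of type $FP_\infty$, $m\geq2$, $\asdim G\leq m$ and $H^m(G;\Z G)=0$. If $H^{m-1}(G;\Z G)$ is diffuse, then $G$ has the rounding property in degree $m-1$.
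\end{proposition}

\begin{proof}
Let $\pi$ be as in Proposition \ref{prop:projection}. Since it is controlled, there are finitely many integral cocycles $\theta_1,\dots,\theta_r$ such that, for each $(m-1)$-cell $\sigma$ with location $x_\sigma$, we have $\pi\sigma^*=x_\sigma\theta_{i(\sigma)}$ for some index $i(\sigma)$. Let $\Omega=G\times\{1,\dots,r\}$, and define $\Theta:\Z[\Omega]\to C^{m-1}_{\Z}$ by $\Theta(x,i)=x\theta_i$. The image of $\Theta$ is the whole group of cocycles. So $\Omega$ is a generating system for $H^{m-1}(G;\Z G)$, and Lemma \ref{lem:independent} applies to it.

A real cocycle $z=\pi z$ equals $\Theta c$, where $c=\sum_\sigma z(\sigma)\,(x_\sigma,i(\sigma))$ is supported in $\supp z$. Decomposing $c$ gives
\[
z=\Theta k+\Theta s+\sum_i\lambda_i\,\Theta y_i .
\]
Here $\Theta k$ is integral, and $\|\Theta s\|_\infty$ is at most a fixed multiple of $\varepsilon$. Each $\Theta y_i$ is an integral coboundary supported in a ball, centered in $\supp y_i$, whose radius $\rho_1$ depends only on $\rho$. The integral coboundaries supported in $B[1,\rho_1]$ form a finitely generated abelian group, so all of them have primitives supported in a single ball $B[1,\rho_2]$. By translation, $\Theta y_i=\delta e_i$ with $e_i$ supported within $\rho_2$ of $\supp y_i$. Take $e=\sum\lambda_ie_i$.
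\end{proof}

\begin{theorem}\label{thm:diffuse}
Let $G$ be a group of type $FP$ with $\cd G=n\geq1$ and $\asdim G<\infty$. If $H^n(G;\Z G)$ is diffuse, then $\asdim G=n$.
\end{theorem}

\begin{proof}
Let $m=\asdim G$. By Corollary \ref{cor:high}, $m\geq n$. Suppose that $m>n$. Then $m\geq2$ and $H^m(G;\Z G)=0$. The module $H^{m-1}(G;\Z G)$ is either zero or $H^n(G;\Z G)$, so it is diffuse. Proposition \ref{prop:diffuse} and Theorem \ref{thm:lower} now give $\asdim G\leq m-1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pd}]
Such a group $G$ is torsion-free and of type $FP$, with $\cd G=n$, and $H^n(G;\Z G)$ is infinite cyclic. If $n=0$, then $G$ is trivial. Otherwise, the square of a nontrivial element generates an infinite cyclic subgroup that acts trivially on $H^n(G;\Z G)$. This module is therefore diffuse, by Example \ref{ex:cyclic} and Lemma \ref{lem:induce}. If $\asdim G<\infty$, then Theorem \ref{thm:diffuse} applies.
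\end{proof}

\section{Arithmetic groups}\label{sec:arith}

It remains to prove Theorem \ref{thm:arith}. We first recall the necessary structure theory. Let $\mathbf G$ be a connected semisimple $\Q$-group of $\Q$-rank $r\geq1$. The chambers of its rational Tits building are the minimal parabolic $\Q$-subgroups, which $\mathbf G(\Q)$ permutes by conjugation. We orient all chambers using one ordering of the types of vertices. The \emph{Steinberg module} $\St$ is the reduced homology of the building in its top degree $r-1$. It is a submodule of the free abelian group on the chambers. We use three standard facts.

\begin{enumerate}
\item[(a)] (Solomon--Tits; see \cite[\S8]{BoSe73}.) The abelian group $\St$ is generated by the \emph{apartment classes}
\[
A=\sum_{w\in W}\sgn(w)\,[w\mathbf Pw^{-1}],
\]
where $\mathbf S$ is a maximal $\Q$-split torus, $W$ is its relative Weyl group, and $\mathbf P$ is a minimal parabolic $\Q$-subgroup containing $\mathbf S$.

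\item[(b)] (Borel--Tits \cite[\S7]{BoTi65}.) Let $\chi$ be a root of $\mathbf S$ such that $2\chi$ is not a root. There is a $\Q$-homomorphism $\iota:\SL_2\to\mathbf G$ with finite kernel that sends the diagonal matrices into $\mathbf S$, the upper unipotent matrices into the root group $\mathbf U_\chi$, and $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ to a representative of the reflection $r_\chi\in W$.

\item[(c)] (Borel--Serre \cite[\S11]{BoSe73}.) A torsion-free arithmetic subgroup $\Gamma\leq\mathbf G(\Q)$ is of type $FP$ and has cohomological dimension $n=\dim X-r$. If $\Gamma$ preserves the orientation of $X$, then $H^n(\Gamma;\Z\Gamma)\cong\St$ as $\Z\Gamma$-modules.
\end{enumerate}

The top cohomology module of a group of type $FP$ is finitely generated. So (c) implies that $\St$ is finitely generated over every arithmetic subgroup.

The maps from $\St_2$ constructed in the next proof are familiar from the theory of modular symbols; compare \cite{AsRu79} and \cite{Ree91}.

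\begin{proposition}\label{prop:steinberg}
For every arithmetic subgroup $\Gamma\leq\mathbf G(\Q)$, the $\Z\Gamma$-module $\St$ is diffuse.
\end{proposition}

\begin{proof}
Let $A$ be an apartment class as in (a), and choose $\chi$ and $\iota$ as in (b). Let $W_+$ be the set of $w\in W$ with $\mathbf U_\chi\subseteq w\mathbf Pw^{-1}$. Each $w\mathbf Pw^{-1}$ contains exactly one of $\mathbf U_\chi$ and $\mathbf U_{-\chi}$, so $W=W_+\sqcup r_\chi W_+$. Hence
\[
A=E-r_\chi E,\qquad\text{where}\quad E=\sum_{w\in W_+}\sgn(w)\,[w\mathbf Pw^{-1}].
\]
The stabilizer of $\infty\in\mathbb P^1(\Q)$ in $\SL_2(\Q)$ is the upper triangular subgroup. Its image under $\iota$ lies in $\mathbf S\mathbf U_\chi$, and hence in every parabolic subgroup occurring in $E$. So it fixes $E$. Consequently, the rule $[g\infty]\mapsto\iota(g)E$ defines an $\SL_2(\Q)$-equivariant homomorphism from $\Z[\mathbb P^1(\Q)]$ to the free abelian group on the chambers, and it sends $[\infty]-[0]$ to $A$. Since $\SL_2(\Q)$ is $2$-transitive on $\mathbb P^1(\Q)$, the translates of $[\infty]-[0]$ generate $\St_2$. We therefore obtain an equivariant map $\St_2\to\St$ whose image contains $A$.

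Because $\iota$ is defined over $\Q$, the group $\SL_2(\Z)\cap\iota^{-1}(\Gamma)$ has finite index in $\SL_2(\Z)$. Let $H$ be a torsion-free subgroup of finite index in it. Then $\iota$ embeds $H$ in $\Gamma$, and $\St_2$ is a diffuse $\Z H$-module by Example \ref{ex:farey}.

Finitely many apartment classes generate $\St$ over $\Z\Gamma$. Apply the construction to each of them, and use Lemma \ref{lem:induce}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:arith}]
Neither $\asdim$ nor $\vcd$ changes on passing to a subgroup of finite index. So we may assume that $\Gamma$ lies in $\mathbf G(\Q)$, is torsion-free, and preserves the orientation of $X$. By \cite{Ji04}, $\asdim\Gamma<\infty$. If the $\Q$-rank is zero, then $\Gamma\backslash X$ is a closed aspherical manifold, and Theorem \ref{thm:pd} applies. Otherwise, combine (c), Proposition \ref{prop:steinberg} and Theorem \ref{thm:diffuse}.
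\end{proof}

These arguments do not decide whether $\asdim G=\cd G$ for every group of type $FP$ with finite asymptotic dimension. By Theorem \ref{thm:diffuse}, that would follow from a positive answer to the next question.\medskip

\noindent\textbf{Question.} \emph{If $G$ is of type $FP$, with $\cd G=n\geq1$ and $\asdim G<\infty$, must $H^n(G;\Z G)$ be diffuse?}

\end{document}
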